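# The Plateau problem in pseudo-hyperbolic space for arbitrary achronal boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Seppi, Smith and Toulisse proved that every non-negative sphere at infinity of $\mathbf H^{p,q}$ bounds a unique complete maximal $p$-submanifold. We solve the Plateau problem for every admissible 1-Lipschitz boundary over every open set. The boundary may be finite, ideal or mixed, it may contain lightlike-related points, and $q$ may be infinite. We identify the singular set exactly, show that the solution strictly maximizes volume, and prove a stability estimate with optimal Hölder exponent. A local curvature estimate shows that entire maximal graphs are automatically complete and have non-positive Ricci curvature, in every codimension.

## 1. Introduction

### Previous results

Seppi–Smith–Toulisse [SST, Theorem A] proved that, for finite $q$, taking the asymptotic boundary is a homeomorphism from complete maximal $p$-submanifolds of $\mathbf H^{p,q}$ onto non-negative $(p-1)$-spheres. This extended results for $q=1$ [BoS] and $p=2$ [CTT, LTW]. The best further results known to me are the following.

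* **Finite boundaries.** Labourie–Toulisse–Wolf [LTW] treat $p=2$, for deformable strongly positive curves. Li [Li] treats smooth, strictly acausal data on smooth bounded domains in flat $\mathbf R^{p,q}$. Rough and partly lightlike data are understood in codimension one, by Bartnik–Simon [BS] and Bartnik [Ba].
* **Completeness.** Trebeschi [Tr] proved that properly embedded maximal hypersurfaces ($q=1$) are complete.
* **Curvature.** After Ishihara [Is], Moriani–Trebeschi [MT] proved that complete maximal $p$-submanifolds have non-positive scalar curvature, and non-positive Ricci curvature when $q=1$.

### Setting

Fix $p\ge2$ and $1\le q\le\infty$. Let $W$ be a Euclidean space of dimension $q+1$ (a separable Hilbert space if $q=\infty$), with unit sphere $S^q$. Equip $E=\mathbf R^p\oplus W$ and $V=\mathbf R\oplus E=\mathbf R^{p+1}\oplus W$ with the form
$$\langle (y,w),(y',w')\rangle=y\cdot y'-w\cdot w'.$$
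Euclidean norms are written $|\cdot|$. We use the quadric $\mathbf H=\{x\in E:\langle x,x\rangle=-1\}$, which double covers the projective model of $\mathbf H^{p,q}$. *Maximal* means smooth, spacelike, $p$-dimensional and of zero mean curvature.

Let $D=\{\xi\in S^p:\xi_0>0\}$ and $\overline{\mathbf H}=\overline D\times S^q\subset V$. Identify $x=(y,w)\in\mathbf H$ with
$$\hat x=(1,x)/\sqrt{1+|y|^2}\in\overline{\mathbf H}.$$
This identifies $\mathbf H$ with $D\times S^q$, the space $\mathbf R^p$ with $D$, and the ideal boundary with $\partial D\times S^q$. The graph of an $S^q$-valued map $u$ over a subset of $D$ becomes $\{(y,U(y))\}\subset E$, where $U=\sqrt{1+|y|^2}\,u$.

A subset of $\overline{\mathbf H}$ is *achronal* if $\langle a,b\rangle\le0$ for all its points $a,b$. Equivalently, it is the graph of a 1-Lipschitz map $u$, for the spherical or the chordal distances. Since
$$\langle x-z,x-z\rangle=-2(1+\langle x,z\rangle)\qquad(x,z\in\mathbf H),$$
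over $D$ this is also equivalent to $U$ being 1-Lipschitz. A smooth graph is spacelike if and only if $|du|<1$, or equivalently $|DU|<1$.

Let $\Omega\subset D$ be **any** non-empty open set, with closure and boundary taken in $\overline D$. A map $\varphi:\partial\Omega\to S^q$ is *admissible* if it is 1-Lipschitz and takes values in a cap
$$C_m=\{w\in S^q:w\cdot o\ge m\},\qquad o\in S^q,\ m>0.$$
For $\Omega=D$ and $q<\infty$, the graphs of admissible maps are exactly the lifts of non-negative spheres [SST, §4.1 and Lemma 8.1].

Let $\Lambda$ be the graph of $\varphi$. Its *null hull* $\mathcal N(\Lambda)$ is the set of points of $\overline{\mathbf H}$ that are finite positive linear combinations of points of $\Lambda$. It is the union of the totally lightlike simplices with vertices in $\Lambda$. Let $K\subset\Omega$ be the set of points of $\Omega$ lying under $\mathcal N(\Lambda)$. If $\Omega=D$, then $K=\emptyset$.

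A **solution** is a 1-Lipschitz extension $u:\overline\Omega\to S^q$ of $\varphi$ whose graph is maximal over $\Omega\setminus K$.

### Results

**Theorem A.** *Let $\Omega\subset D$ be a non-empty open set and let $\varphi$ be admissible.*

1. *There is exactly one solution $u$.*
2. *Every 1-Lipschitz extension of $\varphi$ equals $u$ on $K$, and its graph contains a lightlike segment through each point over $K$. Thus $\Omega\setminus K$ is exactly the set where the graph of $u$ is smooth and spacelike.*
3. *If $\varphi_1,\varphi_2$ are admissible with values in $C_m$, their solutions satisfy*
$$\sup_{\overline\Omega}|u_1-u_2|\le\frac{\sqrt2}{m}\Big(\sup_{\partial\Omega}|\varphi_1-\varphi_2|\Big)^{1/2}.$$
*For $q\geq3$ the exponent $1/2$ is optimal when $\Omega$ is the unit ball of $\mathbf R^p$. If admissible $\varphi_n$ converge uniformly to $\varphi$, then $u_n\to u$ in $C^\infty_{\rm loc}(\Omega\setminus K)$.*
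4. *Let $u'\ne u$ be a 1-Lipschitz extension of $\varphi$ such that $A=\{u'\neq u\}$ is bounded in $\mathbf R^p$. Over $A$, the graph of $u'$ has strictly smaller volume than that of $u$. In particular, for bounded $\Omega$, $u$ is the unique volume maximizer.*

**Theorem B.** *Let $M$ be a maximal graph over a closed ball of $\mathbf R^p$. Let $z\in M$ and $r>0$ satisfy $\langle x-z,x-z\rangle\ge r^2$ for all $x\in\partial M$. Then, with $C$ depending only on $p$,*
$$\operatorname{dist}_M(z,\partial M)\ge C^{-1}\operatorname{arccosh}(1+r^2/4),\qquad -(p-1)\le \operatorname{Ric}_z\le\frac{C}{\log(1+r^2/4)}.$$

**Corollary C.** *Every entire maximal graph is complete and has $\operatorname{Ric}\le0$. Taking the asymptotic boundary is a homeomorphism from entire maximal graphs onto admissible maps $\partial D\to S^q$, and its inverse satisfies the estimate in A(3). For $q<\infty$, every connected properly immersed maximal submanifold without boundary is an entire graph.*

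Complete spacelike $p$-submanifolds are entire graphs [SST, §3.3]. So the case $\Omega=D$, $q<\infty$ recovers the theorem of [SST], which we do not use. Even in that case we remove the completeness hypothesis and obtain an explicit modulus of continuity.

To my knowledge, Theorem A and automatic completeness are new for $q\ge2$, and $\operatorname{Ric}\le0$ is new for $p\geq3$, $q\ge2$. The Ricci bound is attained by products $\mathbf H^1\times\mathbf H^{p-1}$ [MT]. Section 8 shows that it cannot be upgraded to non-positive sectional curvature, the property suggested in [MT].

**Sources of ideas.** Section 3 is a weighted version of the two-point maximum principle of [CTT, LTW, SST]. The weight makes the test function continuous on a compact space. Section 4 adapts the gradient estimate of Cheng–Yau [CY] and Jost–Xin [JX], and Calabi's treatment of the top Ricci eigenvalue of affine spheres [Cal]. Sections 5 and 7 follow the general scheme of [BS, Li]. The use of exposed points in Section 6 is modelled on Caffarelli's localization theorem [Caf].

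## 2. Preliminaries

We often use that the orthogonal complement in $E$ of a positive definite $p$-plane is negative definite.

We also use the following gluing fact. A continuous map on $\overline D$ that is locally 1-Lipschitz on $\Omega$ and 1-Lipschitz on $\overline D\setminus\Omega$ is 1-Lipschitz. To see this, cut a geodesic at its first and last points outside $\Omega$.

**Lemma 1** (a variant of Kirszbraun's theorem). *A 1-Lipschitz map $\varphi$ from a subset of $S^p$ to $C_m$ extends to a 1-Lipschitz map $S^p\to C_m$.*

*Proof.* By induction over a countable dense set and continuity, it suffices to add one point $\xi$. We first find $w$ with $|w|\le1$, $w\cdot o\ge m$ and $w\cdot\varphi(\eta)\ge\xi\cdot\eta$ for all $\eta$. By weak compactness it suffices to treat finitely many $\eta_i$. By the minimax theorem it then suffices to show
$$|b+so|\ge \xi\cdot\sum t_i\eta_i+sm,\qquad\text{where } b=\sum t_i\varphi(\eta_i),\quad t_i,s\ge0.$$
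We have $|b|\ge|\sum t_i\eta_i|$, because $\varphi(\eta_i)\cdot\varphi(\eta_j)\ge\eta_i\cdot\eta_j$. Also $b\cdot o\ge m|b|$, so $|b+so|\ge|b|+sm$. This proves the inequality.

Now add a non-negative multiple of $o$ to $w$ to make it a unit vector. The lower bounds persist, and we set $\varphi(\xi)=w$. ∎

**Lemma 2.** *Let $\Lambda\subset\overline D\times C_m$ be compact and achronal. Then $\mathcal N(\Lambda)$ is compact. If the graph of a 1-Lipschitz map $u$ contains $\Lambda$, then it contains every point of $\mathcal N(\Lambda)$ over the domain of $u$.*

*Proof.* A combination $a=\sum t_ia_i$ with $t_i>0$ and $a_i\in\Lambda$ is non-zero. It is null exactly when all $\langle a_i,a_j\rangle$ vanish, and it is then a positive multiple of a point of $\overline{\mathbf H}$.

Totally isotropic subspaces of $V$ have dimension at most $p+1$. By Carathéodory's theorem, each point of $\mathcal N(\Lambda)$ therefore has a representation with at most $p+1$ terms. Moreover $\sum t_i\le1/m$. This gives compactness.

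If $a=(\xi,w)\in\mathcal N(\Lambda)$, then $1-w\cdot u(\xi)=\sum t_i\langle a_i,(\xi,u(\xi))\rangle\le0$, so $u(\xi)=w$. ∎

In particular $\Omega\setminus K$ is open. If $a=\sum t_ia_i\in\mathcal N(\Lambda)$ lies over $\Omega$, then $a\neq a_1$. The rays through $a+sa_1$, for small $|s|$, form a lightlike segment in $\mathcal N(\Lambda)$. This proves A(2).

### Formulas on a maximal submanifold

Let $M$ be maximal, with metric $g$ and second fundamental form $h$. Write $(\cdot,\cdot)=-\langle\cdot,\cdot\rangle$ on its normal bundle in $\mathbf H$, and $\|\cdot\|$ for the intrinsic norms of tangent and normal tensors. For $v\in E$, the function $f(x)=\langle x,v\rangle$ satisfies
$$\operatorname{Hess}f=fg+\langle h,v\rangle,\qquad \Delta f=pf,\qquad\|\nabla f\|^2=\langle v,v\rangle+f^2+\|v^{\rm nor}\|^2. \tag{1}$$

Let $A_\alpha$ be the components of $h$ in an orthonormal normal frame, viewed as symmetric endomorphisms. Put $\mathsf S=\sum A_\alpha^2\geq0$. The Gauss and Bochner formulas give
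$$\operatorname{Ric}=-(p-1)g+\mathsf S,\qquad \tfrac12\Delta\|\nabla f\|^2=\|\operatorname{Hess}f\|^2+\|\nabla f\|^2+\mathsf S(\nabla f,\nabla f). \tag{2}$$

For a graph, $g_{ij}=\delta_{ij}-U_i\cdot U_j$, and $(0,U_{ij})-g_{ij}x-h_{ij}$ is tangent. Applying $(a,b)\mapsto b-DU\,a$, which kills tangent vectors, and taking the trace gives
$$g^{ij}U_{ij}=p\,(U-y^kU_k). \tag{3}$$
Normal vectors have the form $(DU^*w,w)$. So if $|DU|\le L<1$ over a bounded set, their Euclidean and intrinsic norms are comparable, and the untraced identity gives
$$|D^2U|\le C(1+\|h\|). \tag{4}$$

**Lemma 3.** *A solution takes values in the closed convex cone generated by $\varphi(\partial\Omega)$, and hence in $C_m$.*

*Proof.* Suppose $v\in W$ and $\varphi\cdot v\ge0$. Put $v'=v+\varepsilon o$ with $\varepsilon>0$. By Lemma 2, $u\cdot v'>0$ on $\partial\Omega\cup K$. Thus $\{u\cdot v'\le0\}$ is a compact subset of $\Omega\setminus K$. By (1), $U\cdot v'$ has no negative local minimum there, so $u\cdot v'\geq0$. Let $\varepsilon\to0$ and apply the Hahn–Banach theorem. ∎

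## 3. Uniqueness and stability

Fix $c>0$, and put
$$\kappa(\xi,w)=w\cdot o+c\,\xi_0,\qquad \Theta(a,b)=\frac{\langle a,b\rangle}{\kappa(a)\kappa(b)}.$$
The function $\Theta$ is continuous on $(\overline D\times C_m)^2$, including at ideal points.

**Proposition 4.** *Let $M_1,M_2\subset D\times C_m$ be maximal. Then $\Theta$ has no positive local maximum at an interior point of $M_1\times M_2$.*

*Proof.* On $\mathbf H$ put $\ell(y,w)=w\cdot o+c$ and $\beta(x,z)=1+\langle x,z\rangle$. Then $\Theta=\beta/(\ell(x)\ell(z))$, and $\Delta\ell=p(\ell-c)$ on each $M_i$.

Suppose $\Theta$ has a local maximum $\mu>0$ at $(x,z)$. Then $\Phi=\beta-\mu\,\ell(x)\ell(z)$ has a local maximum $0$ there. For $X\in T_xM_1$ and $Y\in T_zM_2$, the equation $d\Phi=0$ reads
$$\langle X,z\rangle=\mu\,\ell(z)\,d\ell(X),\qquad\langle x,Y\rangle=\mu\,\ell(x)\,d\ell(Y).$$
Hence the mixed part of the Hessian of $\Phi$ is
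$$B(X,Y)=\langle X,Y\rangle-\langle X,z\rangle\langle x,Y\rangle/\beta .$$

We claim that all singular values of $B$ are at least $1$. The vector $d=x-z$ has $\langle d,d\rangle=-2\beta<0$, so there is a positive definite $p$-plane $P\subset d^\perp$. Both tangent spaces project isomorphically onto $P$. Given $X\neq0$, let $Y\neq0$ have the same projection. The Cauchy–Schwarz inequality in $P^\perp$ gives
$$-\langle X-Y,X-Y\rangle\ge\frac{\langle X-Y,d\rangle^2}{2\beta}=\frac{(\langle X,z\rangle+\langle x,Y\rangle)^2}{2\beta}\ge\frac{2\langle X,z\rangle\langle x,Y\rangle}{\beta}.$$
Thus $2B(X,Y)\ge\|X\|^2+\|Y\|^2\ge2\|X\|\|Y\|$, which proves the claim.

Choose orthonormal bases with $B(X_i,Y_i)\ge1$. Summing the Hessian of $\Phi$ over the vectors $(X_i,Y_i)$ gives
$$0\ge\Delta_x\Phi+\Delta_z\Phi+2p=2p\Phi+\mu pc\,(\ell(x)+\ell(z))>0,$$
a contradiction. ∎

**Proof of the estimate in A(3), and of uniqueness.** Let $u_1,u_2$ be solutions and $\delta=\sup|\varphi_1-\varphi_2|$. By Lemma 3, $\Theta$ is defined on the compact product of their graphs. Let $(a,b)$ be a maximum point.

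Suppose the maximum is positive. By Proposition 4 and symmetry, we may assume $a\in\mathcal N(\Lambda_1)$. Write $a=\sum t_ia_i$ with $a_i=(\xi_i,\varphi_1(\xi_i))$. The point $a_i'=(\xi_i,\varphi_2(\xi_i))$ satisfies $\langle a_i',b\rangle\le0$, so
$$\langle a_i,b\rangle\le\langle a_i-a_i',b\rangle\le\delta.$$
Since $\kappa(a)\ge m\sum t_i$ and $\kappa(b)\ge m$, the maximum is at most $\delta/m^2$.

So in all cases $\Theta\le\delta/m^2$. Evaluating at the two points over one $\xi$ gives
$$\tfrac12|u_1(\xi)-u_2(\xi)|^2\le(1+c)^2\delta/m^2.$$
Let $c\to0$. The case $\delta=0$ is uniqueness. ∎

## 4. Interior estimates

**Lemma 5.** *At a point of a maximal submanifold, let $\lambda$ be the largest eigenvalue of $\mathsf S$, with unit eigenvector $e_1$. Extend $e_1$ by radial parallel transport and put $s=\mathsf S(e_1,e_1)$. At that point,*
$$\tfrac12\Delta s\ge p\lambda\Big(\frac{\lambda}{p-1}-1\Big).$$

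*Proof.* Simons' identity, in this signature (cf. [Is]), reads
$$(\Delta h)_\alpha=-pA_\alpha+\sum_\beta\operatorname{tr}(A_\alpha A_\beta)A_\beta+\mathsf SA_\alpha+A_\alpha\mathsf S-2\sum_\beta A_\beta A_\alpha A_\beta .$$
It follows by commuting derivatives in the Codazzi equation. The normal curvature contributes $A_\alpha\mathsf S-\sum A_\beta A_\alpha A_\beta$. The two tangential curvature terms contribute $(\mathsf S-p+1)A_\alpha$ and $-A_\alpha+\sum\operatorname{tr}(A_\alpha A_\beta)A_\beta-\sum A_\beta A_\alpha A_\beta$.

Complete $e_1$ to an orthonormal basis and put $b_{ijk}=(h_{ij},h_{1k})$. Dropping the non-negative terms in $\nabla h$, we get
$$\tfrac12\Delta s\ge\sum_\alpha g\big((\Delta h)_\alpha e_1,A_\alpha e_1\big)=-p\lambda+\lambda^2+T_1+T_2-2T_0,$$
where
$$T_1=\sum\|A_\beta A_\alpha e_1\|^2,\qquad T_2=\sum b_{ijk}^2,\qquad T_0=\sum g(A_\alpha A_\beta e_1,A_\beta A_\alpha e_1)=\sum b_{ijk}b_{ikj}.$$
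By Cauchy–Schwarz, $T_1\ge T_0$. Since $h$ is trace-free, $\sum_i(b_{ii1}-b_{i1i})=-\lambda$, and the term $i=1$ of this sum is zero. Therefore
$$T_2-T_0=\tfrac12\sum(b_{ijk}-b_{ikj})^2\ge\sum_{i\ge2}(b_{ii1}-b_{i1i})^2\ge\frac{\lambda^2}{p-1}.$$
The lemma follows. ∎

**Proof of Theorem B.** Put $f=-\langle\cdot,z\rangle$, $G=\|\nabla f\|^2$ and $R=r^2/2$. Since the ball is convex, $M$ is achronal and $f\ge1$. On $\partial M$ we have $f\ge1+R$. By (1), $\|z^{\rm nor}\|^2\le G$.

*Step 1: the gradient of $f$.* Let $0<\sigma\le R$, $\chi=1+\sigma-f$ and $a=4(p-1)$. Consider a positive maximum of $\chi^aG$ on $\{\chi\ge0\}$. It is attained in the interior of $M$. Put $e_1=\nabla f/\|\nabla f\|$ there. The first- and second-order conditions for $\log(\chi^aG)$ give
$$t:=\operatorname{Hess}f(e_1,e_1)=\frac{aG}{2\chi},\qquad\tfrac12\Delta G\le\Big(2+\frac2a\Big)t^2+pft.$$
By (1),
$$\mathsf S(\nabla f,\nabla f)\ge G\|h_{11}\|^2\ge\langle h_{11},z\rangle^2=(t-f)^2.$$
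So (2) and $\Delta f=pf$ give
$$\tfrac12\Delta G\ge t^2+\frac{(pf-t)^2}{p-1}+(t-f)^2\ge\Big(2+\frac4a\Big)t^2-6ft.$$
Comparing the two bounds, $G/\chi=2t/a\le(p+6)f$ at the maximum. Hence $\chi^aG\le(p+6)(1+\sigma)\sigma^{a+1}$ on $\{\chi\ge0\}$.

At a point with $1<f\le1+R/2$, choose $\sigma=2(f-1)$. Where $f=1$ we have $G=0$. We obtain
$$G\le C f(f-1)\qquad\text{on }\{f\le1+R/2\}. \tag{5}$$
Thus $\operatorname{arccosh}f$ has bounded gradient on $\{1<f\le 1+R/2\}$. This proves the distance estimate.

*Step 2: curvature.* Let $L=\log(1+R/2)$ and $\chi=L-\log f$. On $\{\chi\ge0\}$ we have $\Delta\chi\ge-p$, and (5) gives $\|\nabla\chi\|^2\le C(1-1/f)\le CL$.

Consider a positive maximum of $\chi^2\lambda$ on this set, and take $s$ as in Lemma 5. Since $s\le\lambda$ with equality at that point, $\chi^2s$ also has a local maximum there. Hence
$$0\ge\frac{\Delta s}{s}+\frac{2\Delta\chi}{\chi}-\frac{6\|\nabla\chi\|^2}{\chi^2}\ge2p\Big(\frac\lambda{p-1}-1\Big)-\frac{CL}{\chi^2}.$$
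It follows that $\chi^2\lambda\le(p-1)L^2+CL$ throughout the set. Since $\chi(z)=L$, we get $\lambda(z)\le p-1+C/L$. Now use (2). ∎

**Lemma 6.** *Let $U_n$ define maximal graphs over a closed ball $Q\subset\mathbf R^p$. Suppose $U_n\to U$ uniformly and $|U(y)-U(y')|<|y-y'|$ for $y\ne y'$. Then in the interior of $Q$ the convergence is $C^\infty_{\rm loc}$, and the graph of $U$ is maximal.*

*Proof.* Take concentric balls $Q''\Subset Q'\Subset Q$. By compactness, for large $n$ Theorem B applies with a uniform $r$ to points over $Q'$ in the graph over $Q$. It also applies to points over $Q''$ in the graph over $Q'$. So $\|h\|^2=\operatorname{tr}\mathsf S\le C$ over $Q'$, and intrinsic balls of a fixed radius $r_0$ about points $z$ over $Q''$ stay over $Q'$.

Let $v\in E$, $|v|=1$, and $f=\langle\cdot,v\rangle$. Over $Q'$ we have $|f|\le C$, and (1) gives $\|\operatorname{Hess}f\|\le C(1+\|\nabla f\|)$. Follow the geodesic from $z$ in the direction of $\nabla f$ for length $s\le r_0$. Gronwall's inequality and Taylor's formula give
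$$s\|\nabla f(z)\|\le C+Cs^2(1+\|\nabla f(z)\|).$$
A small fixed $s$ yields $\|\nabla f(z)\|\le C$.

Thus unit tangent vectors have bounded Euclidean length, which means $|DU_n|\le L<1$ on $Q''$. By (4), $D^2U_n$ is bounded there, so (3) is uniformly elliptic with uniformly Lipschitz coefficients. Schauder estimates for $U_n\cdot w$, uniform in unit vectors $w\in W$, inductively bound all derivatives of $U_n$ on smaller balls. Interpolation upgrades uniform convergence to smooth convergence. ∎

## 5. A barrier, and the smooth Dirichlet problem

Put $N=2p+3$. For $z\in\mathbf H$, $v\in E$ and $\varepsilon>0$, define on $\mathbf H$
$$\rho(x)=\tfrac12\langle x-z,x-z\rangle=-1-\langle x,z\rangle,\qquad\tau(x)=\langle x-z,v\rangle,\qquad F=\rho-\varepsilon\max(\tau,0)^N. \tag{6}$$

**Lemma 7.** *For every $B\ge1$ there is $\varepsilon_0(p,B)>0$ with the following property. If $|z|,|v|\le B$ and $\varepsilon\le\varepsilon_0$, then the restriction of $F$ to a maximal submanifold $M$ has no interior local minimum at a point $x$ with $|x|\le B$, $\rho(x)\ge0$ and $\tau(x)\ge1/B$.*

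*Proof.* At such a point put $s=\varepsilon N\tau^{N-1}=O(\varepsilon)$. Implied constants depend only on $p$ and $B$. Since $\nabla F=0$, the vector $n=x-z-sv$ is orthogonal to $T_xM$. Hence
$$0\le-\langle n,n\rangle=2s\tau-2\rho-s^2\langle v,v\rangle.$$
So $\rho=O(s)$ and $-\langle n,n\rangle\le2s\tau+O(s^2)$. Cauchy–Schwarz in $(T_xM)^\perp$ gives
$$(\tau-s\langle v,v\rangle)^2=\langle v,n\rangle^2\le\big(\|\nabla\tau\|^2-\langle v,v\rangle\big)\big(-\langle n,n\rangle\big).$$
Therefore $s\|\nabla\tau\|^2/\tau\ge\frac12-O(s)$. By (1),
$$\Delta F=p(1+\rho)-sp\langle x,v\rangle-(N-1)\frac{s\|\nabla\tau\|^2}{\tau}\le-1+O(s).$$
This is negative for small $\varepsilon$, which is impossible at a minimum. ∎

For $0\le t\le1$ define a self-map of $C_m$ by
$$c_t(w)=tw'+\sqrt{1-t^2|w'|^2}\;o,\qquad w'=w-(w\cdot o)o.$$
Differentiation gives $|dc_t|\le t$. The map $c_0$ is constant and $c_1$ is the identity.

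**Proposition 8.** *Let $q<\infty$, let $\Omega\subset\mathbf R^p$ be bounded with smooth boundary, and let $\psi:S^p\to C_m$ be smooth with $|d\psi|<1$. There is a maximal graph over $\overline\Omega$, smooth up to the boundary, with boundary values $\psi$.*

*Proof.* We use the continuity method for the data $\psi_t=c_t\circ\psi$. At $t=0$ the constant map is a solution.

*Openness.* At a maximal graph, the linearized mean curvature operator is, up to bundle isomorphisms, the Jacobi operator [SST, §7.1]
$$J\sigma=\Delta^\perp\sigma-p\sigma-\sum(\sigma,h_{ij})h_{ij}.$$
It is elliptic, self-adjoint and negative definite under Dirichlet conditions, hence invertible between the usual Hölder spaces. The implicit function theorem gives openness. Schauder theory for (3) shows that the resulting solutions are smooth up to the boundary.

For closedness we prove estimates independent of $t$. Let $M$ be a solution, $\Gamma=\partial M$, and $\Sigma$ the graph of $\psi_t$. By the gluing fact, $M$ is achronal.

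*Step 1: tangent planes along $\Gamma$.* Fix $x_0\in\Gamma$. Let $\nu$ and $v$ be the inward unit conormals of $\Gamma$ in $M$ and in $\Sigma$. They lie in $Y=T_{x_0}\mathbf H\cap(T_{x_0}\Gamma)^\perp$, which has signature $(1,q)$.

A non-zero vector of $Y$ whose projection is tangent to $\partial\Omega$ differs from a non-zero vector of $W$ by an element of $T_{x_0}\Gamma$. It is therefore timelike. So one component of $\{k\in Y\setminus\{0\}:\langle k,k\rangle\ge0\}$ projects strictly inward, and the other strictly outward. Hence
$$\nu=\cosh\theta\,v+\sinh\theta\,\omega,\qquad\theta\ge0,\quad\omega\in Y\cap v^\perp,\quad\langle\omega,\omega\rangle=-1,$$
and the null vector $k=v+\omega$ projects strictly inward. The possible triples $(t,x_0,\omega)$ lie in a compact set, so all constants below are uniform.

Use (6) with this $v$ and with $z=x_0-\delta k\in\mathbf H$. Then
$$\rho=\tfrac12\langle x-x_0,x-x_0\rangle+\delta\langle x-x_0,k\rangle,\qquad\tau=\delta+\langle x-x_0,v\rangle.$$
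On $\Gamma$, the first term of $\rho$ is at least $2c|x-x_0|^2$ for some $c>0$. The products $\langle x-x_0,k\rangle$ and $\langle x-x_0,v\rangle$ are $O(|x-x_0|^2)$ there. Fix $\delta>0$ so small that $z$ lies over the complement of $\overline\Omega$ and $\rho\ge c|x-x_0|^2$ on $\Gamma$.

Then $\rho\ge0$ on $M$. Indeed, write $z=(z_+,z_-)$. For $y\in\Omega$, the segment from $z_+$ to $y$ meets $\partial\Omega$ at some $y'$, and
$$|z_--U(y)|\le|z_--U(y')|+|U(y')-U(y)|\le|z_+-y'|+|y'-y|=|z_+-y|.$$

For a small fixed $\varepsilon$ we have $F\ge F(x_0)=-\varepsilon\delta^N$ on $\Gamma$. At a point of $M$ where $F<F(x_0)$ we would have $\tau>\delta$. So Lemma 7 gives $F\ge F(x_0)$ on all of $M$. Differentiating along $\nu$,
$$\delta e^{-\theta}=\delta\langle\nu,k\rangle\ge\varepsilon N\delta^{N-1}\cosh\theta.$$
This bounds $\theta$. Hence unit tangent vectors of $M$ along $\Gamma$ have bounded Euclidean length.

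*Step 2: uniform ellipticity.* By (2), $\|\nabla\langle\cdot,v\rangle\|^2$ is subharmonic for every $v\in E$. So the bound of Step 1 holds on all of $M$, and $|DU|\le L<1$.

*Step 3: Hölder continuity of $DU$.* Let $d(y)=\operatorname{dist}(y,\partial\Omega)$. Theorem B on the ball of radius $d(y)$, with $r^2=(1-L^2)d(y)^2$, and (4) give $|D^2U|\le C/d$.

We use Krylov's boundary estimate [GT, Theorem 9.31]. Suppose $w$ vanishes on the flat boundary of a half-ball, $Dw$ and $a^{ij}w_{ij}$ are bounded, and $a^{ij}$ is uniformly elliptic. Then the oscillation of $w/y_p$ on concentric half-balls of radius $r$ is at most $Cr^\alpha$. Here $C$ and $\alpha\in(0,1)$ depend only on these bounds and the half-ball.

Apply this, using (3), to the components of $U-\sqrt{1+|y|^2}\,\psi_t$ after flattening the boundary. We obtain
$$|U(y)-U(y_0)-DU(y_0)(y-y_0)|\le C|y-y_0|^{1+\alpha}\qquad(y_0\in\partial\Omega,\ y\in\overline\Omega).$$
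Put $\gamma=\alpha/(2+\alpha)$, and consider $B(y,r)\cap\Omega$ with $r\le1$.

* If $d(y)\ge2r^{1-\gamma}$, the affine Taylor polynomial at $y$ approximates $U$ there within $Cr^2/d(y)\le Cr^{1+\gamma}$.
* Otherwise, the one at a nearest boundary point does so within $Cr^{(1-\gamma)(1+\alpha)}=Cr^{1+\gamma}$.

By Campanato's characterization of Hölder spaces, $U$ is bounded in $C^{1,\gamma}(\overline\Omega)$. Schauder estimates for (3) now bound all derivatives. With Step 2, this gives closedness. ∎

## 6. Existence

Let $\Omega$ and $\varphi$ be as in Theorem A. Extend $\varphi$ to $\psi:S^p\to C_m$ by Lemma 1.

The map $\psi$ is a uniform limit of smooth maps $\psi_n:S^p\to C_m$ with $|d\psi_n|<1$, each with values in a finite-dimensional subspace containing $o$. These are constructed in three steps.

1. If $q=\infty$, compose with the 1-Lipschitz map $w\mapsto\Pi w+|w-\Pi w|\,o$, where $\Pi$ projects orthogonally onto a large finite-dimensional subspace of $o^\perp$.
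2. Compose with $c_t$, for $t<1$ close to $1$.
3. Average over $SO(p+1)$ with a smooth kernel, so concentrated that the average has norm greater than $t$, and normalize.

Each step preserves $C_m$.

Exhaust $\Omega$ by smooth open sets $\Omega_n\Subset\Omega$. Let $u_n$ be given by Proposition 8 on $\Omega_n$ with data $\psi_n$, and let it equal $\psi_n$ on $\overline D\setminus\Omega_n$. Each $u_n$ is 1-Lipschitz on $\overline D$.

The images of all the $\psi_n$ have a compact closed convex hull, which avoids $0$. By Lemma 3, every $u_n$ takes values in its radial projection, which is compact. By Arzelà–Ascoli, a subsequence converges uniformly to a 1-Lipschitz map $u:\overline D\to C_m$ extending $\varphi$. Let $\mathcal G$ be its graph.

**Proposition 9.** *If $a\in\mathcal G$ lies over $\Omega$ and $\langle a,b\rangle=0$ for some $b\in\mathcal G\setminus\{a\}$, then $a\in\mathcal N(\Lambda)$.*

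*Proof.* Among totally isotropic subspaces of $V$ that contain $a,b$ and are spanned by points of $\mathcal G$, choose $P$ of maximal dimension. Lemma 2 gives $\mathcal N(\mathcal G)=\mathcal G$. So $\mathcal C=\mathbf R_{\ge0}(\mathcal G\cap P)$ is a convex cone of dimension at least $2$, with compact base $\mathcal C\cap\{w\cdot o=1\}$.

Choose $\hat z\in\mathcal G$ in the relative interior of $\mathcal C$. The coordinate $\xi_0$ is non-negative on $\mathcal C$ and positive at $a$, so $z\in\mathbf H$. We have
$$\mathcal G\cap\hat z^\perp=\mathcal G\cap P. \tag{7}$$
Indeed, if $b'\in\mathcal G\cap\hat z^\perp$, the form $\langle b',\cdot\rangle$ is non-positive on $\mathcal C$ and vanishes at a relative interior point. So it vanishes on $P$, and $b'\in P$ by maximality.

*Claim: no exposed ray of $\mathcal C$ lies over $\Omega$.* Suppose a linear form $\lambda$ on $V$ is non-positive on $\mathcal C$ and vanishes there only on the ray of $\hat x_0$, where $x_0$ lies over $\Omega$. Choose $v\in E$ with
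$$\tau(x)=\langle x-z,v\rangle=\lambda(1,x)-\lambda(1,z),$$
and use the notation (6). Then $\tau(x_0)>0$ and $\rho(x_0)=0$. On $\mathcal G\cap\mathbf H$ we have $\rho\ge0$. By (7), a point $x\ne x_0$ of this set with $\rho(x)=0$ satisfies $\tau(x)<\tau(x_0)$.

Take a small closed ball $Q\subset\Omega$, centred under $x_0$, over which $\tau>\tau(x_0)/2$ on $\mathcal G$. On the compact part of $\mathcal G|_{\partial Q}$ where $\tau\ge\tau(x_0)$, the function $\rho$ has a positive lower bound. On the remaining part, $F>F(x_0)$ for every $\varepsilon>0$. Hence, for all small $\varepsilon$,
$$\min_{\mathcal G|_{\partial Q}}F>F(x_0).$$

Let $z_n$ be the point of the graph of $u_n$ in the fibre of $z$, and define $\rho_n,\tau_n,F_n$ using $z_n$ and $v$. Then $\rho_n\ge0$ on that graph, and $\tau_n\ge\tau(x_0)/4$ over $Q$ for large $n$. Choose $B$ in Lemma 7 independently of $n$, and fix a small $\varepsilon\le\varepsilon_0$. For large $n$ we have $Q\subset\Omega_n$, and by uniform convergence $F_n$ attains its minimum over $Q$ at an interior point. This contradicts Lemma 7 and proves the claim.

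By Straszewicz's theorem, the exposed points of a finite-dimensional compact convex set are dense in its extreme points. As $\Omega$ is open, no extreme ray of $\mathcal C$ lies over $\Omega$. Hence $a=\sum t_ia_i$, with $t_i>0$ and with $a_i\in\mathcal G\cap P$ not over $\Omega$.

The arc from $a$ to $a_i$ lies in $\mathcal G$ and contains a point over $\partial\Omega$. This point is $a_i'=\alpha_ia+\beta_ia_i\in\Lambda$, with $\alpha_i\ge0$ and $\beta_i>0$. Therefore
$$\Big(1+\sum\frac{t_i\alpha_i}{\beta_i}\Big)a=\sum\frac{t_i}{\beta_i}a_i',$$
and $a\in\mathcal N(\Lambda)$. ∎

**Proof of existence and of smooth dependence.** By Proposition 9, on every closed ball $Q\subset\Omega\setminus K$ the limit $U$ strictly decreases distances. Lemma 6 shows that its graph is maximal in the interior of $Q$. So $u|_{\overline\Omega}$ is a solution, and A(1) is proved.

Now let admissible data $\varphi_n$ converge uniformly to $\varphi$. They eventually take values in $C_{m/2}$, so their solutions converge uniformly to $u$ by Section 3. A closed ball $Q\subset\Omega\setminus K$ misses the corresponding sets $K_n$ for large $n$. Otherwise we could pass to a limit in the bounded representations from the proof of Lemma 2 and find a point of $Q\cap K$. Lemma 6 then gives smooth convergence. ∎

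**Proof of Corollary C.** Let $M$ be an entire maximal graph. Its defining map $u$ has $|du|<1$ on $D$ and extends to $\overline D$. Integrating along geodesics gives $\langle\hat z,a\rangle<0$ for $z\in M$ and every other point $a$ of the closed graph.

Taking $z=(0,o)$ to be the point over the origin shows that $u\cdot o>0$ on $\overline D$. So the boundary values are admissible, and $u$ is their solution.

For any $z\in M$, the same strict inequality on the compact ideal boundary shows that $\langle x-z,x-z\rangle\to\infty$ as $x$ leaves compact subsets of $M$. Apply Theorem B over larger and larger balls, so that $r\to\infty$. The distance estimate gives completeness, and the curvature estimate gives $\operatorname{Ric}_z\le0$.

By Theorem A, the boundary map is a bijection with continuous inverse. It is continuous because 1-Lipschitz maps that converge locally uniformly on $D$ converge uniformly on $\overline D$.

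Finally, if $q<\infty$, the projection $\mathbf H\to\mathbf R^p$ is proper. On a connected properly immersed spacelike $p$-manifold it is a proper local diffeomorphism, hence a covering, hence a diffeomorphism. ∎

## 7. Volume maximization

We prove A(4). The volume of an achronal graph over $A$ is
$$\operatorname{Vol}(U)=\int_A J_U\,dy,\qquad J_U=\sqrt{\det(\delta_{ij}-U_i\cdot U_j)}.$$
By A(2), $A$ is an open subset of $\Omega\setminus K$. Let $M,M'$ be the graphs of $U,U'$ over the compact set $\overline A$.

Fix $z\in M'$ over $A$, and consider $f=\langle\cdot,z\rangle$ on $M$. It exceeds $-1$ at the point in the fibre of $z$. It is at most $-1$ over $\partial A$, where $M$ and $M'$ agree. So it has a maximum at a point $x$ over $A$, where
$$z\perp T_xM,\qquad\langle x,z\rangle>-1,\qquad B:=-\operatorname{Hess}_xf\ge0. \tag{8}$$
Let $Z\subset A$ be the set of $y$ such that $x=(y,U(y))$ satisfies (8) for some $z\in M'$. This set is $\sigma$-compact.

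Let $(x,z)$ and $(\tilde x,\tilde z)$ satisfy (8), with $y,\tilde y$ in a fixed closed ball of $A$. Write $\Pi_x$ for the orthogonal projection onto $T_xM$. Then
$$\Pi_x(z-\tilde z)=(\Pi_{\tilde x}-\Pi_x)\tilde z=O(|y-\tilde y|).$$
Since $\langle z-\tilde z,z-\tilde z\rangle\ge0$, the component of $z-\tilde z$ in $(T_xM)^\perp$ is also $O(|y-\tilde y|)$. Thus $z=(Y(y),U'(Y(y)))$ is a well-defined, locally Lipschitz function of $y\in Z$, and $Y(Z)\supset A$.

Differentiate $\langle z,\partial_jx\rangle=0$ at almost every point of $Z$. This shows that the tangential component of $dz$ is $B$, viewed as an endomorphism of $T_xM$. The other component lies in a negative definite space, so
$$0\le\langle dz,dz\rangle\le g(B\,\cdot,B\,\cdot).$$
By (1), $\operatorname{tr}B=-p\langle x,z\rangle<p$. As $B\ge0$, this gives $\det B<1$. The area formula and the chain rule now yield
$$\operatorname{Vol}(U')\le\int_Z(J_{U'}\circ Y)\,|\det DY|\,dy\le\int_Z(\det B)\,J_U\,dy<\operatorname{Vol}(U).\qquad∎$$

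## 8. Two examples

### The exponent $1/2$ is optimal

Let $q\ge3$, let $\Omega$ be the unit ball of $\mathbf R^p$, and write $y=(y_1,y_2,y'')$. For small $t>0$, prescribe on $|y|=1$ the following values in $\mathbf R^4\subset W$:
$$U_1=\big(y_1,\ \sqrt{1-t^2}\,y_2,\ ty_2^2/4,\ *\big),\qquad U_2=\big(\sqrt{1-t^2}\,y_1,\ y_2,\ ty_2^2/4,\ *\big).$$
The last entry is the positive number that makes $|U_j|^2=2$. The corresponding maps $\varphi_j$ take values in a fixed cap and differ by $O(t^2)$.

We check that they are 1-Lipschitz. The $j$-th entry of $U_j$ is $y_j$. Let $\{i,j\}=\{1,2\}$. Using $|y|=1$, the other three entries form a smooth map $\Psi_j$ of $(y_i,y'')$ on the closed unit ball of $\mathbf R^{p-1}$. Its last entry is $\sqrt{1+|y''|^2}+O(t^2)$ in $C^1$. Hence
$$|d\Psi_j|^2\le\big(1-\tfrac34t^2+O(t^4)\big)dy_i^2+\big(\tfrac34+O(t^2)\big)|dy''|^2.$$
So $\Psi_j$ is 1-Lipschitz for small $t$, and therefore so is $U_j$.

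The two boundary points of the $j$-th graph with $y_j=\pm1$ are lightlike related. By Lemma 2, the solution contains the segment joining them. So the third entry of $U_1(0)$ is $0$, while that of $U_2(0)$ is $t/4$. The solutions thus differ by order $t$, while the data differ by $O(t^2)$. This completes the proof of Theorem A.

### Sectional curvature can be positive

We use the classical Hessian metric of a homogeneous convex cone. The sign of its curvature was studied by Tsuji [Ts].

Let $\mathcal C\subset\mathbf R^8$ be the cone of pairs $(A,B)$ of positive definite symmetric matrices, of sizes $3$ and $2$, with $A_{11}=B_{11}$. Put
$$F=-2\log\det A-\tfrac32\log\det B+\log A_{11}.$$
Pairs $(L,L')$ of lower triangular matrices with positive diagonal and $L_{11}=L'_{11}$ act transitively on $\mathcal C$ by congruence. Such a pair acts with determinant $(\det L)^4(\det L')^3/L_{11}^2$, and it changes $F$ by minus the logarithm of this number. Also $D^2F>0$ at $(I,I)$. So $D^2F$ is a homogeneous, hence complete, metric, and $\det D^2F=ce^{2F}$ for a constant $c$.

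Give $\mathbf R^8\oplus(\mathbf R^8)^*$ the quadratic form $(x,\eta)\mapsto\eta(x)/8$. Since $dF_x(x)=-8$, the map $\iota(x)=(x,dF_x)$ takes values in $\mathbf H^{8,7}$. Its induced metric is $g=D^2F/8$. For the Laplacian of $D^2F$ we have
$$\Delta x^k=-\tfrac12F^{kl}F^{ij}F_{ijl}=-F^{kl}F_l=x^k,\qquad\Delta F_k=\tfrac12F^{ij}F_{ijk}=F_k.$$
Thus $\Delta_g\iota=8\iota$, and $\iota$ is a complete maximal submanifold.

The set $\{B_{12}=0\}$ is the fixed set of an isometry, so it is totally geodesic. For the metric $D^2F$ it is the product of a line with
$$\Big(\{A>0\},\ 2\operatorname{tr}\big((A^{-1}dA)^2\big)+\tfrac12(d\log A_{11})^2\Big).$$
This factor is the graph of $2^{-1/2}\log A_{11}$ over the symmetric space of positive definite $3\times3$ matrices.

Let $k$ be an orthogonal matrix with first row $(1,1,1)/\sqrt3$. On the totally geodesic flat $A=k\operatorname{diag}(e^{t_1},e^{t_2},e^{t_3})k^{T}$, $\sum t_i=0$, the function $\log A_{11}=\log(\sum e^{t_i}/3)$ has positive definite Hessian. By the Gauss equation, the corresponding tangent planes of the graph have **positive** sectional curvature.

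## References

* [Ba] R. Bartnik, *Regularity of variational maximal surfaces*, Acta Math. 161 (1988).
* [BS] R. Bartnik, L. Simon, *Spacelike hypersurfaces with prescribed boundary values and mean curvature*, Comm. Math. Phys. 87 (1982).
* [BoS] F. Bonsante, J.-M. Schlenker, *Maximal surfaces and the universal Teichmüller space*, Invent. Math. 182 (2010).
* [Caf] L. Caffarelli, *A localization property of viscosity solutions to the Monge–Ampère equation and their strict convexity*, Ann. of Math. 131 (1990).
* [Cal] E. Calabi, *Complete affine hyperspheres I*, Symposia Math. 10 (1972).
* [CY] S.-Y. Cheng, S.-T. Yau, *Maximal space-like hypersurfaces in the Lorentz–Minkowski spaces*, Ann. of Math. 104 (1976).
* [CTT] B. Collier, N. Tholozan, J. Toulisse, *The geometry of maximal representations of surface groups into $SO_0(2,n)$*, Duke Math. J. 168 (2019).
* [GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.
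* [Is] T. Ishihara, *Maximal spacelike submanifolds of a pseudo-Riemannian space of constant curvature*, Michigan Math. J. 35 (1988).
* [JX] J. Jost, Y.-L. Xin, *Some aspects of the global geometry of entire space-like submanifolds*, arXiv:math/0110239.
* [LTW] F. Labourie, J. Toulisse, M. Wolf, *Plateau problems for maximal surfaces in pseudo-hyperbolic space*, Ann. Sci. Éc. Norm. Supér. 57 (2024).
* [Li] Y. Li, *Dirichlet problem for maximal graphs of higher codimension*, arXiv:1807.11795.
* [MT] A. Moriani, E. Trebeschi, *On the scalar curvature of complete maximal spacelike submanifolds in pseudo-hyperbolic spaces*, arXiv:2411.10352.
* [SST] A. Seppi, G. Smith, J. Toulisse, *On complete maximal submanifolds in pseudo-hyperbolic space*, arXiv:2305.15103.
* [Tr] E. Trebeschi, *Constant mean curvature hypersurfaces in anti-de Sitter space*, Int. Math. Res. Not. (2024).
* [Ts] T. Tsuji, *On homogeneous convex cones of non-positive curvature*, Tokyo J. Math. 5 (1982).
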